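\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\title[Primitive Equations without Thermal Diffusion]{Primitive Equations without Thermal Diffusion: Finite-Time Blow-up from Smooth Data without Forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

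\begin{document}

\begin{abstract}
The viscous primitive equations with a purely transported temperature are considered in a periodic channel with stress-free top and bottom. Global well-posedness is known as soon as the temperature diffuses horizontally or vertically. We show that it fails without thermal diffusion: in two, and hence in three dimensions, there are smooth initial data for which the temperature gradient blows up in finite time. No force and no heat source is used. The initial velocity can be an arbitrarily small shear flow, and the initial temperature can be arbitrarily small in $C^\vartheta$ for any $\vartheta<1/2$. The proof separates the parabolic from the transported unknowns and builds a cascade of thin temperature filaments, each of which stretches and folds the next one through the vertical velocity.
\end{abstract}

\maketitle

\section{Introduction and main results}

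The primitive equations describe large-scale flows in the ocean and the atmosphere. They arise from the Boussinesq equations when the vertical momentum equation is replaced by the hydrostatic balance. This paper concerns the global regularity problem for the viscous primitive equations in which the temperature does not diffuse.

Heat and salt diffuse much more slowly in water than momentum does, so this is a natural limiting case. It is also the last one in a hierarchy of models with partial diffusion, all others of which are globally well-posed. The system is parabolic in the horizontal velocity and hyperbolic in the temperature. The vertical velocity links the two parts, and in the horizontal directions it is no smoother than the temperature. We show that this suffices to create a singularity.

\subsection{Primitive equations without thermal diffusion}
Let $\TT=\R/2\pi\mathbb Z$ and $\Omega=\TT\times(0,\pi)$. The velocity $u=(v,w)$, the temperature $T$ and the pressure $p$ satisfy
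\begin{equation}\label{eq:PE}
\left\{\begin{aligned}
\partial_tv+v\partial_xv+w\partial_zv-\Delta v+\partial_xp&=0,\\
\partial_zp+T=0,\qquad \partial_xv+\partial_zw&=0,\\
\partial_tT+v\partial_xT+w\partial_zT&=0,\\
(v,T)|_{t=0}&=(v_0,T_0)
\end{aligned}\right.
\end{equation}
in $\Omega$, with the boundary conditions
\begin{equation}\label{eq:BC}
\partial_zv=0,\qquad w=0\qquad\text{for }z\in\{0,\pi\}.
\end{equation}
Data and solutions are called smooth if the even extension of $v$ and the odd extensions of $w$ and $T$ are smooth on $\TT^2$. The vertical mean of $v$ is constant, and we normalize it to zero. In the three-dimensional system $x\in\TT^2$, $v$ has two components, and $\partial_x$ is replaced by the horizontal gradient and divergence.

\subsection{Previous results}
The analysis of the primitive equations goes back to Lions, Temam and Wang \cite{LTW}. With full viscosity and diffusivity, global strong well-posedness in three dimensions is due to Cao and Titi \cite{CT07}. Cao, Li and Titi showed that vertical diffusivity alone \cite{CT12,CLT14a} or horizontal diffusivity alone \cite{CLT14b} is enough, even if the viscosity is only horizontal \cite{CLT16,CLT20}. Hussein, Saal and Wrona \cite{HSW} treated horizontal viscosity with physical boundary conditions by a direct approach. See also \cite{WZ} and the survey \cite{LT}. Without any viscosity, smooth solutions can blow up \cite{CINT,Wong}.

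For the viscous system without thermal diffusion, Luo, Wang and Du \cite{LWD} proved local well-posedness for strictly stratified data in two dimensions. Luo and Wang \cite{LW} obtained global solutions for small $H^4$ perturbations of a stably stratified state of rest. To our knowledge, global regularity for general smooth data has been open even in two dimensions. For the non-hydrostatic counterpart, the two-dimensional viscous Boussinesq equations without thermal diffusion, it holds by the results of Chae \cite{Chae} and of Hou and Li \cite{HL}.

\subsection{Main results and discussion}

\begin{theorem}[Blow-up in finite time]\label{thm:main}
Let $v_0=v_0(z)$ be a smooth shear flow, and assume that there are $z_1,z_2\in(0,\pi)$ with
\begin{equation}\label{eq:res}
v_0(z_1)=v_0(z_2),\qquad v_0'(z_1)v_0'(z_2)\neq0,\qquad v_0''(z_1)\neq v_0''(z_2).
\end{equation}
Then for all $t_0,\eps_0>0$ and $\vartheta\in(0,1/2)$ there is $T_0\in C_c^\infty(\Omega)$ with $\|T_0\|_{C^\vartheta}<\eps_0$ such that the maximal smooth solution of \eqref{eq:PE}, \eqref{eq:BC} has existence time $t_{\max}\le t_0$. The functions $v,\nabla v,w,T$ are bounded on $[0,t_{\max})\times\Omega$, while
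\[
\limsup_{t\to t_{\max}}\|\nabla T(t)\|_\infty=\infty .
\]
\end{theorem}

Condition \eqref{eq:res} holds for every non-zero multiple of $\cos z+\cos2z$, with $z_1=\pi/2$ and $z_2=2\pi/3$.

\begin{corollary}[Three dimensions]\label{cor:3D}
The unforced, non-rotating viscous primitive equations without thermal diffusion on $\TT^2\times(0,\pi)$ have smooth solutions which blow up in finite time.
\end{corollary}

Thus the thermal diffusion in the global results above cannot be removed altogether. In two dimensions the hydrostatic approximation destroys the global regularity of \cite{Chae,HL}. Our proof uses the vertical viscosity, and it does not cover rotation or a strictly stable stratification.

Our estimates resemble those of \cite{HSW} in that they treat a partially dissipative hydrostatic system as it stands. One uses smoothing where it is available, only propagates regularity elsewhere, and couples the two parts by anisotropic product estimates which exploit the vertical integral in $w$. Here the smoothed unknowns are $\partial_zv$ and the effective flux of \cite{CT12,CLT20}. The counterpart of the tri-linear estimates of \cite{HSW} is \eqref{eq:prod}. It gives stability estimates which remain useful for arbitrarily thin filaments.

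The mechanism is as follows. On small horizontal scales $\partial_z^2w\approx T$. Consider a filament of amplitude $\delta$ and thickness $L$ with a \emph{fold}, that is, a point with vertical tangent. It induces a vertical velocity of size $\delta L^{1/2}$, with gradient $\delta L^{-1/2}$, along the whole vertical line through the fold. Let the fold lie near height $z_1$ and move along with a particle near height $z_2$. In scaled variables the fluid near this particle obeys $\xi''=f(\xi)+s^2$, and $f$ can be prescribed through the cross-section of the filament. We choose $f$ so that it stretches a second filament exponentially and then folds it, with the new fold following a particle near height $z_1$. Because the stretching is exponential, the second filament can be initially small in a norm of high order. We take $\delta$ only slightly larger than $L^{1/2}$, so that the quadratic errors stay below the thickness $L$.

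Several ingredients are borrowed. Blow-up through successively finer layers was developed for the forced porous media equation in \cite{CMZ,ABC1}. Iterations of exact solutions with convergent initial data, the data being selected by a problem with a terminal condition, appear in the unforced constructions \cite{Z1,Z2,ABC2}; the former two build on OpenAI's construction for the Euler equations. Integrating a large field in time along trajectories is Pfaffelmoser's idea for the Vlasov--Poisson system \cite{Pf}. Lemma~\ref{lem:wkb} is geometric optics, and Lemma~\ref{lem:model} is a variant of Abel's tautochrone problem.

\subsection{Organization of the paper}
Section~\ref{sec:pre} contains the reformulation of the equations and the notion of a carrier, which is our induction hypothesis. In Section~\ref{sec:ins} a filament is inserted into a carrier, and in Section~\ref{sec:next} the resulting solution is shown to be a carrier again. The main results are proven in Section~\ref{sec:blow}. Auxiliary results are collected in Section~\ref{sec:aux}.

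\section{Preliminaries}\label{sec:pre}

\subsection{Function spaces and notations}
Sets are described in $\Omega$, and functions are extended to $\TT^2$ with their parity. Let $\Pi f$ be $f$ minus its vertical mean, and let $If$ be the vertical primitive of $\Pi f$ with mean zero. For odd $f$,
\[
I^2f(x,z)=\int_0^\pi\mathcal G(z,z')f(x,z')\,dz',\qquad \mathcal G=-\tfrac1\pi\min(z,z')\big(\pi-\max(z,z')\big).
\]
We write $D_t=\partial_t+u\cdot\nabla$. A \emph{trajectory} is an integral curve $P=(P_1,P_2)$ of $u$. A \emph{column} is a vertical line at a fixed time, and $(t,x,z)$ lies \emph{over} a set $\cZ$ if $(t,x)\in\cZ$.

Let $Y=L^\infty_xL^{3/2}_z$. Since $\sup_z|If|\le C\|f(x,\cdot)\|_{L^{3/2}}$, and by the one-dimensional heat kernel bounds, for $t\le1$
\begin{equation}\label{eq:prod}
\begin{gathered}
\|(If)g\|_{3/2}\le C\min\big\{\|f\|_Y\|g\|_{3/2},\ \|f\|_{3/2}\|g\|_Y\big\},\\
\|e^{t\Delta}f\|_Y+\|\nabla e^{t\Delta}f\|_Y\le Ct^{-5/6}\|f\|_{3/2}.
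\end{gathered}
\end{equation}

\subsection{Parabolic and transported unknowns}
Put $\omega=v_z$ and $q=w_z-IT=-I\omega_x-IT$, so that
\begin{equation}\label{eq:u}
v=I\omega,\qquad w=Iq+I^2T.
\end{equation}
Differentiating the momentum equation in $z$ and using the equation for $T$ gives
\begin{align*}
(\partial_t-\Delta)\omega&=\partial_x(T-v\omega)-\partial_z(w\omega),\\
(\partial_t-\Delta)q&=\partial_x\big[\Pi(w\omega-vw_z)+I(vT)\big]+\Pi(wT)+\partial_zT .
\end{align*}
With $y=(\omega,q)$ and $a=(y,T)$ the system therefore reads
\begin{equation}\label{eq:sys}
(\partial_t-\Delta)y=\cD\big(T,\cN(a,a)\big),\qquad D_tT=0 .
\end{equation}
Here $\cD$ is linear and of first order, with coefficients built from $I$ and $\Pi$. The bilinear map $\cN$ consists of products $(If)g$ with $f,g\in\{\omega,q,T,IT\}$. If arbitrary functions $\omega,T$ leave residuals $R_\omega,R_T$ in their equations, then $q=-I\omega_x-IT$ leaves the residual
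\begin{equation}\label{eq:Rq}
R_q=-I\partial_xR_\omega-IR_T.
\end{equation}
We also record
\begin{equation}\label{eq:Du}
|\nabla^ku|\le C\|\nabla^ky\|_Y+C\int|\nabla^kT|\,dz,\qquad v_t=\omega_z-q_x-\Pi(w\omega-vw_z).
\end{equation}

\begin{lemma}[Local theory]\label{lem:loc}
There are $C_0$ and $t_0\in(0,1]$, depending only on $v_0$, with the following properties.
\begin{enumerate}
\item[(a)] For smooth $T_0$ with $|T_0|\le1$ there is a unique maximal smooth solution. On compact subintervals of $[0,t_{\max})$ it depends continuously on $T_0$ in $C^\infty$. One has $|a|+|u|\le C_0$ for $t\le t_0$. If $t_{\max}\le t_0$, then $\nabla T$ is unbounded.
\item[(b)] Let $|a|,|a'|\le2C_0$, and on $[t',t]\subset[0,t_0]$ let
\[
(\partial_t-\Delta)\tilde y=\cD\big(0,\cN(a,\tilde y)+\cN(\tilde y,a')\big)+F_0+\operatorname{div}F_1+F_2 .
\]
Then
\[
\|\tilde y(t)\|_Y\le C\Big(\|\tilde y(t')\|_Y+\sup_{[t',t]}\|(F_0,F_1)\|_{3/2}+\int_{t'}^t\|F_2\|_\infty\Big).
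\]
The same holds with $L^\infty$ in place of both $Y$ and $L^{3/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:u}, $u$ is of order zero in $a$. The usual product and commutator estimates give, for $s\ge3$,
\[
\tfrac{d}{dt}\|a\|_{H^s}^2+\|\nabla y\|_{H^s}^2\le C(1+\|a\|_{W^{1,\infty}})^2\|a\|^2_{H^s}.
\]
This also holds for the Fourier--Galerkin truncations of the equations for $(\omega,T)$. It yields existence, and continuation as long as $\|a\|_{W^{1,\infty}}$ is bounded. The corresponding estimate for differences yields uniqueness and continuous dependence.

Duhamel's formula gives $\|y(t)\|_\infty\le\|y(0)\|_\infty+Ct^{1/2}(1+\sup\|y\|_\infty)^2$, whence the bound by $C_0$. Part (b) follows from \eqref{eq:prod}, since the terms containing $\tilde y$ carry a factor $Ct_0^{1/6}$. Applied to $\nabla y$, part (b) shows that $\nabla y$ is bounded if $\nabla T$ is.
\end{proof}

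Let $v^0(t)=e^{t\partial_z^2}v_0$. By \eqref{eq:res} we can fix $\kappa>0$ and decrease $t_0$ so that $C_0t_0\le\kappa$ and the following holds. The intervals $|z-z_i|\le5\kappa$ are disjoint and contained in $(0,\pi)$, and for $t\le t_0$ and $z,z'$ in different ones of them
\begin{equation}\label{eq:layers}
|v^0_z(t,z)|\ge2\kappa,\qquad |v_t^0(t,z)-v_t^0(t,z')|\ge4\kappa .
\end{equation}
The sets $\Lambda_i=\{|z-z_i|\le3\kappa\}$ are called \emph{layers}.

\subsection{Carriers}
For an integer $N\ge20$ and a large number $K$ put
\begin{gather*}
B=(\log K)^{1/4},\qquad H=e^{B^2},\qquad S=H^5,\qquad \delta=K^{-N},\qquad\tau=K^{-1/8},\\
L=\delta^2K^{-1/2}=\tau^{16N+4},\qquad \eps=\delta^2K^{-1},\qquad h=L/\tau,\qquad D=16N+6 .
\end{gather*}
Constants $c,C$ depend only on $N$ and on the data fixed above. We write $A\lesssim A'$ or $A=O(A')$ if $|A|\le H^CA'$. We always assume $K\ge K_0(N)$ with $K_0(N)$ sufficiently large. Then $e^{CB}\le H$, and $H^C$ is smaller than every positive power of $K$ that occurs. The symbol $o(1)$ refers to $K\to\infty$ with $N$ fixed.

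For a solution we set
\[
m(t,x)=\sup_z|\nabla u|+\int(1+|\nabla T|)\,dz .
\]
A trajectory $P$ is \emph{tame} on $J$ if $\int_{J'}m(t,P_1(t))\,dt\le B|J'|+1/B$ for all intervals $J'\subset J$.

A carrier is a solution with a marked, empty tube which is stretched to thickness $L$ and then folds. The fold follows a particle of the other layer.

\begin{definition}[Carrier]\label{def:car}
A \emph{$(K,N)$-carrier} consists of
\begin{itemize}
\item times $0\le t_1\le t_2\le t_*-1/H$ and $t_*+1/H\le t_3\le t_0$, and an ordering $(i,j)$ of $\{1,2\}$;
\item a smooth solution $\bar a$ on $[0,t_3]$ with $\bar v(0)=v_0$, and a trajectory $\gamma$ of it, the \emph{target};
\item a non-decreasing function $Q\colon[t_1,t_3]\to[K,1/L]$, with $Q_1:=Q(t_1)$;
\item trajectories $\Psi(t,r,b)$, $(r,b)\in\cR_3$, where $\cR_l=\{|r|\le l/H,\ Q_1|b|\le lH^{50}\}$. The map $\Psi(t_1,\cdot)$ is an embedding with Jacobian $1$ whose derivatives up to order $200N$ are bounded by $H$.
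\end{itemize}
On the \emph{tube} $\Psi(t,\cR_3)$ we regard $r,b$ as functions of $(t,x,z)$, and we put
\[
\varphi=Q_1b,\qquad\lambda=|\nabla\varphi|=Q_1|\partial_r\Psi|,\qquad \Gamma(t,\alpha)=\Psi(t,Q_1L\alpha,0).
\]
We require the following.

(C0) Either $Q_1=K$ and $t_1\ge1/H$, or the carrier is \emph{initial}. The latter means that $t_1=0$, $\bar T=0$, $Q\equiv1/L$, $\varphi_z\ge\lambda/H$ at $t=0$, and $\cZ=[0,t_3]\times\TT$ in (C4).

(C1) All space-time derivatives of $\bar a$ up to order $200N$ are bounded by $H$. Moreover $|\bar T|\le1-1/H$, $\|\nabla\bar T\|_{3/2}\le B$, and $\|\nabla^k\bar T(0)\|_\infty\le M_kH^k$ for all $k\ge1$, where $M_k$ is the $L^1$-norm of the $k$-th derivative of a fixed mollifier. On $[t_1,t_3]$,
\[
|\bar\omega-v^0_z|+|\bar D_t\bar v-v^0_t|\le\kappa-1/H .
\]

(C2) The target and the trajectories in $\supp\bar T$ are tame on $[0,t_3]$, and those in the tube are tame on $[0,t_1]$. On $[t_1,t_3]$ the tube lies in $\Lambda_i$ and has diameter at most $1$. At time $t_1$ its distance from $\supp\bar T$ is at least $1/H$. Both $|\Gamma_2(t_*,0)-z_i|$ and $|\gamma_2(t_*)-z_j|$ are at most $\kappa-1/H$.

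(C3) Along trajectories in the tube, $1/H\le\lambda(t)/\lambda(s)\le HQ(t)/Q(s)$ for $t_1\le s\le t$.

(C4) There is a closed set $\cZ\subset[t_1,t_3]\times\TT$, with $1/H$-neighbourhood $\cZ^+$, such that on the tube, for $t\ge t_1$,
\[
\varphi_z\ge\lambda/H\ \text{ at points not over }\cZ,\qquad\lambda\ge1/(HL)\ \text{ at points over }\cZ^+ .
\]
All $(t,\alpha)$ with $\Gamma(t,\alpha)$ over $\cZ^+$ lie in a rectangle $\cP=[t_2,t_3]\times[-\alpha_0,\alpha_0]$, where $1/H\le\alpha_0\le H$. For these $(t,\alpha)$ and all $(x,z)\in\supp\bar T(t)$,
\begin{equation}\label{eq:sep}
|\Gamma_1-x|+|\partial_t\Gamma_1-\bar v(t,x,z)|\ge1/H .
\end{equation}
On $\cP$ the derivatives of $\Gamma$ up to order $3$ are bounded by $H$, and $|\Gamma(t,\alpha)-\Gamma(t,\alpha')|\ge|\alpha-\alpha'|/H$.

(C5) Let $\iota$ be the sign of $v_0''(z_j)-v_0''(z_i)$, and on $\cP$ let
\[
F(t,\alpha)=\iota\big(\Gamma_1(t,\alpha)-\gamma_1(t)\big)+\frac{L(t-t_*)^4}{12\tau^4}.
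\]
There is $\varrho\ge1/H$ such that $F\le0$ where $|t-t_*|,|\alpha|\le\varrho$, and $|F|+|\nabla F|\ge1/H$ elsewhere. At $t=t_*$ one has $|F|+|F_\alpha|\ge|\alpha|/H$. For $|t-t_*|\le H^{-2}$ there is $\alpha$ with $|\alpha|\le H|t-t_*|$ and $F(t,\alpha)\ge-H|t-t_*|^D$.
\end{definition}

By (C5), $F$ and $\nabla F$ vanish at $(t_*,0)$, and $F_{\alpha\alpha}(t_*,0)\le-1/H$. In particular $\Gamma(t_*,0)$ lies over $\cZ$, and it has the same horizontal position and velocity as $\gamma(t_*)$.

\section{Inserting a filament}\label{sec:ins}

Fix a $(K,N)$-carrier. A profile $\Theta\in C_c^\infty(-H^{50},H^{50})$ is \emph{admissible} if its derivatives up to order $200N$ are $O(1)$ and its moments up to order $5N$ vanish. With a fixed $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$, put
\[
\bar\theta=\delta\,\chi(Hr)\,\Theta(\varphi),\qquad \cE_t=\supp\bar T(t)\cup\supp\bar\theta(t).
\]
Then $\bar D_t\bar\theta=0$. We construct an exact solution whose temperature is close to $\bar T+\bar\theta$ for $t\ge t_1$. Let
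\[
\cT_t=\Psi(t,\cR_2),\qquad W=(1+|\nabla\bar T|^2)^{1/2},\qquad n(t,x)=\int\lambda1_{\cT_t}\,dz,
\]
where we set $n=0$ for $t<t_1$. Let $\cZ^\circ$ be the $1/(2H)$-neighbourhood of $\cZ$.

\subsection{Geometry of the tube}

\begin{lemma}\label{lem:geo}
\begin{enumerate}
\item[(a)] Let $\bar P$ be tame and $P'=\bar u(P)+g$. If $d=|P-\bar P|(t')+\int|g|\le H^{-3}$ for some $t'$, then $|P-\bar P|\le Hd$, and $P$ satisfies the tameness inequality for $\bar m$ with $2/B$ in place of $1/B$. The distance between $\cT_t$ and $\supp\bar T(t)$ is $\gtrsim1$.
\item[(b)] On the tube, for $t\ge t_1-1/H$ and $1\le|\beta|\le150N$, the space-time derivatives satisfy $|\partial^\beta(r,b)|\lesssim(\lambda/Q_1)^{|\beta|}$.
\item[(c)] Outside $\cZ$ one has $n\lesssim1$. Every point of $\cT_t$ over $\cZ^\circ$ is within $O(L)$ of some $\Gamma(t,\alpha)$ with $(t,\alpha)\in\cP$. On $\cZ^\circ$, with $\ell=H^CL$,
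\begin{equation}\label{eq:n}
n(t,x)\lesssim L^{-1}\big|\{\alpha\colon(t,\alpha)\in\cP,\ |\Gamma_1(t,\alpha)-x|\le\ell\}\big| .
\end{equation}
The part of $\cT_t$ over $\cZ^\circ$ has area $O(L)$, and $\|\delta\lambda1_{\cT_t}\|_{3/2}\lesssim1/K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) One has $|P-\bar P|'\le(\bar m+CH|P-\bar P|)|P-\bar P|+|g|$, and $\bar m$ is $CH$-Lipschitz in $x$. Now use Gr\"onwall's inequality and (C2).

(b) Along a trajectory, $\nabla\varphi$ solves $k'=-(\nabla\bar u)^Tk$. By (C3) and Lemma~\ref{lem:prop}, the propagator of this equation is $O(\lambda(t)/\lambda(s))$. The tensor $\nabla^k(r,b)$ solves the $k$-th tensor power of this equation, with a source $O(\sum_{1\le l<k}|\nabla^l(r,b)|)$. Induction on $k$ gives the claim for spatial derivatives. Time derivatives follow from $\bar D_t(r,b)=0$.

(c) Since $\partial_r\Psi_1=\varphi_z/Q_1$, a level curve of $\varphi$ crosses a column outside $\cZ$ only from left to right, hence at most once. Thus $n\le H\int\varphi_z1_{\cT_t}dz\lesssim1$.

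From a point over $\cZ^\circ$, follow the gradient line of $\varphi$ to $\{\varphi=0\}$. By (b), $\lambda$ stays comparable and the labels change by $O(1/Q_1)$. The path thus stays in the tube and has length $O(L)$. As $|\partial_\alpha\Gamma|\le H$, a covering by balls of radius $O(L)$ gives \eqref{eq:n} and the bound on the area. Hence $\int_{\cT_t}\lambda\lesssim1$ and $\|\delta\lambda1_{\cT_t}\|_{3/2}\lesssim\delta L^{-1/3}\le1/K$.
\end{proof}

\subsection{The approximate solution}
Let $\zeta(t,x)$ have derivatives $O(1)$, vanish on the $1/(4H)$-neighbourhood of $\cZ$, and equal $1$ outside $\cZ^\circ$. For an initial carrier $\zeta=0$. Otherwise $\lambda\lesssim K$ near $t=t_1$. By (C4) there is then $\rho\gtrsim1$ such that, on the tube and for $t_1-5\rho\le t\le t_1$, one has $\varphi_z\gtrsim\lambda$ and may take $\zeta=1$.

Away from the folds, the velocity induced by the filament is confined to the tube.

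\begin{lemma}[Local response]\label{lem:wkb}
There is $\psi$, supported in $\cT_t\cap\supp\zeta$, such that
\[
u^a=(\psi_z,-\psi_x),\qquad y^a=\big(\psi_{zz},-\psi_{xz}-I(\zeta\bar\theta)\big)
\]
have the following properties. One has $|\nabla^ku^a|\lesssim\delta\lambda^{k-2}$ for $k\le110N$. The residuals of $\bar a+(y^a,\zeta\bar\theta)$ satisfy
\[
|R_\omega|+|R_T-\bar\theta\bar D_t\zeta|\lesssim\eps,\qquad\|\bar\theta\bar D_t\zeta\|_{3/2}\lesssim\eps .
\]
For a non-initial carrier this holds from time $t_1-5\rho$ on, and $\|(y^a,\bar\theta)\|_{H^s}\lesssim\delta K^{s-1/2}$ on $[t_1-5\rho,t_1]$ for $-N-1\le s\le100N$.
\end{lemma}

\begin{proof}
For an initial carrier take $\psi=0$. Otherwise let $\cS^\mu$ be the class of functions $g$ on the tube with $|\partial^\beta g|\lesssim\lambda^\mu(\lambda/K)^{|\beta|}$, up to the orders needed. By Lemma~\ref{lem:geo}(b), $\nabla\varphi\in\cS^1$ and $\zeta\chi(Hr)\in\cS^0$, and $1/\varphi_z\in\cS^{-1}$ on $\supp\zeta$. Let $\Theta_l$ be the $l$-th primitive of $\Theta$, which is compactly supported for $l\le5N$, and let $\Theta_{-1}=\Theta'$.

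The linearized vorticity operator is $\mathcal L\psi=(\bar D_t-\Delta)\psi_{zz}+\psi_z\bar\omega_x-\psi_x\bar\omega_z$. Since $\bar D_t\varphi=0$, for $g\in\cS^\mu$
\[
\mathcal L\big(g\Theta_{l+4}(\varphi)\big)=-\varphi_z^2\lambda^2g\,\Theta_l(\varphi)+\sum_{k=1}^4\tilde g_k\Theta_{l+k}(\varphi),\qquad \tilde g_k\in K^{-k}\cS^{\mu+4}.
\]
We can thus choose $g_l\in\delta K^{-l-1}\cS^{-3}$ successively so that $\psi=\sum_{l=-1}^{3N}g_l\Theta_{l+4}(\varphi)$ satisfies
\[
|\mathcal L\psi-\partial_x(\zeta\bar\theta)|\lesssim\delta K^{-3N-2}\lambda\lesssim\eps .
\]
The quadratic terms $u^a\cdot\nabla\psi_{zz}$ and $u^a\cdot\nabla(\zeta\bar\theta)$ are $O(\delta^2/\lambda)=O(\eps)$, and $u^a\cdot\nabla\bar T=0$. Moreover $\|\bar\theta\bar D_t\zeta\|_{3/2}\lesssim\delta L^{2/3}\le\eps$.

The tube has area $O(1/K)$, which gives the Sobolev bounds for $s\ge0$. For $s<0$ integrate by parts, using $\Theta_l(\varphi)=\varphi_z^{-1}\partial_z\Theta_{l+1}(\varphi)$.
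\end{proof}

Before time $t_1$ the tube may have been vertical, and then the filament has disturbed $\bar T$. We cancel this disturbance by changing the initial temperature. Let $\mathbb L$ be the linearization of \eqref{eq:sys} at $\bar a$, with $u$ given by \eqref{eq:u}. For $R=(R_y,R_T)$ put $[R]_s=\|R_y\|_{L^2H^{s-1}}+\|R_T\|_{L^2H^s}$.

\begin{lemma}[Corrector]\label{lem:cor}
Let $t''\le t_1$ and $t''-t'\gtrsim1$. Let $R$ vanish for $t\ge t'$, with $R_T$ supported in $\cE_t$. Then there is $a^c=(\tilde y,e)$, linear in $R$ and vanishing for $t\ge t''$, with $\supp e\subset\cE_t$ and $\tilde y(0)=(0,-Ie(0))$, such that for integers $|s|\le100N$
\[
\|a^c\|_{L^\infty H^s}+\|\tilde y\|_{L^2H^{s+1}}+[R+\mathbb La^c]_{s+2N}\lesssim[R]_s .
\]
\end{lemma}

\begin{proof}
It suffices to gain one derivative, for $|s|\le102N$, and to repeat the construction on $2N$ consecutive parts of $(t',t'')$. Solve
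\[
\bar D_te+\bar T_zI^2e=-R_T
\]
backward from $e(t')=0$. Then $\supp e\subset\cE_t$. We claim that $\|e\|_{L^\infty H^s}\lesssim[R]_s$.

The function $f=|\nabla^ke|$ satisfies
\[
|\bar D_tf|\le C\bar mf+CW\int f\,dz+g,\qquad\|g\|_2\lesssim\|e\|_{H^{k-1}}+\|R_T\|_{H^k},
\]
where the term $\|e\|_{H^{k-1}}$ is absent for $k=0$. Consider the corresponding equation on the trajectories starting within $H^{-4}$ of $\cE_0$. Its propagator is positive. It is $O(1)$ on $L^\infty$ by Lemma~\ref{lem:gron}, applied to $f/W$. The adjoint equation contains $C\int Wf\,dz\le C\bar m\|f\|_\infty$, so its propagator is $O(1)$ on $L^\infty$ too. By duality and interpolation both are $O(1)$ on $L^2$. Induction on $k$ proves the claim for $s\ge0$.

For $s<0$ let $\chi_{\cE}$ be a transported cut-off, equal to $1$ near $\cE_t$ and supported on these trajectories. The same argument gives $H^k$ bounds for $-\bar D_tg+\chi_{\cE}I^2(\bar T_zg)=\chi_{\cE}g_0$, $g(0)=0$. The claim follows by duality.

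Now solve the $y$-component of $\mathbb L(\tilde y,e)=-R$ forward from $(0,-Ie(0))$. The coefficients of the top order terms are bounded by $CC_0$. Energy estimates, induction on $s$ and duality therefore bound $\tilde y$ in $L^\infty H^s\cap L^2H^{s+1}$ by $O([R]_s)$. Finally multiply $\tilde y$ by a cut-off $\chi_0(t)$ which drops from $1$ to $0$ in $(t',t'')$. The new residual is
\[
\big(\chi_0'\tilde y,\ \chi_0(I\tilde\omega,I\tilde q)\cdot\nabla\bar T\big).
\]
It has the required support and is $O([R]_s)$ in $[\,\cdot\,]_{s+1}$.
\end{proof}

\begin{lemma}[Preparation of the data]\label{lem:prep}
For a non-initial carrier there is $a^p=(y^p,T^p)$ on $[0,t_1]$, depending continuously on $\Theta$, with
\[
a^p(t_1)=(y^a,\bar\theta)(t_1),\qquad y^p(0)=(0,-IT^p(0)),\qquad\supp T^p\subset\cE_t,
\]
and $\|a^p\|_{C^k}\lesssim\delta K^{k+1}$ for $k\le90N$. The residuals of $\bar a+a^p$ are sums of terms which are $O(\eps)$ in $L^1L^\infty$ and, in the $y$-equation, of first derivatives of terms which are $O(\eps)$ in $L^\infty$.
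\end{lemma}

\begin{proof}
Let $\chi_1(t)$ rise from $0$ to $1$ on $[t_1-5\rho,t_1-4\rho]$. Let $a^1$ be $\chi_1(y^a,\bar\theta)$ plus the corrector of $R=\chi_1'(y^a,\bar\theta)$, with $t''=t_1-3\rho$. Then $\|a^1\|_{H^s}\lesssim\delta K^{s-1/2}$ for $s\ge0$. Since $[R]_{-N-1}\lesssim\eps$, Lemmas~\ref{lem:wkb} and \ref{lem:cor} and \eqref{eq:Rq} show that $\mathbb La^1$ has the required form.

Let $R^2$ be the quadratic part of the residual of $\bar a+a^1$. For $t\ge t_1-3\rho$ it has the required form by the proof of Lemma~\ref{lem:wkb}. In general write $u^1\cdot\nabla T^1=\operatorname{div}(u^1T^1)-T^1\operatorname{div}u^1$. Only the corrector contributes to $\operatorname{div}u^1$, so this function is $O(\delta K^{-1/2})$ in $L^2L^2$. With $L^1\subset H^{-2}$ we obtain
\[
[R^2]_{-3}\lesssim\eps,\qquad[R^2]_s\lesssim\delta^2K^{s+2}\quad(s\ge0).
\]
Let $\chi_2$ drop from $1$ to $0$ on $[t_1-2\rho,t_1-\rho]$, let $a^2$ be the corrector of $\chi_2R^2$, and put $a^p=a^1+a^2$. The remaining products involve $a^2$. They are $O(\delta^3K^{10})=O(\eps)$ in $[\,\cdot\,]_3$.
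\end{proof}

For an initial carrier put $T^p(0)=\bar\theta(0)$. In both cases let $T(0)-\bar T(0)$ be the mollification of $T^p(0)$ at scale $K^{-10N}$. Then
\begin{equation}\label{eq:data}
\|\nabla^kT(0)\|_\infty\le M_k(H^k+K^{10Nk})\qquad\text{for all }k\ge1 .
\end{equation}
From now on $a$ is the solution with data $(v_0,T(0))$.

\subsection{\textit{A priori} bounds}

\begin{proposition}[Stability]\label{prop:stab}
The solution $a$ exists on $[0,t_3]$. On $[t_1,t_3]$ one has $T=\bar T+e+\theta$, where $\bar T+e$ and $\theta$ are transported by $u$. With $\tilde y=y-\bar y-y^a$ the following holds.
\begin{enumerate}
\item[(a)] One has
\[
\|\tilde y\|_Y+\|e\|_\infty\lesssim\eps,\qquad\|\nabla\tilde y\|_Y+\|\nabla e\|_\infty\lesssim K^{-1/4},\qquad|\theta-\bar\theta|\lesssim\eps(1+\delta\lambda)1_{\cT_t}.
\]
The support of $\bar T+e$ is within $O(\delta K)$ of $\supp\bar T$. The support of $\theta$ lies in $\Psi(t,\cR_{3/2})$, and on it $\varphi$ is within $O(K^{-1/2})$ of $\supp\Theta$.
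\item[(b)] For $1\le k\le40N$, $\|\nabla^ky\|_Y+\|\nabla^ke\|_\infty\lesssim Q^{k-1}$ and $|\nabla^k\theta|\lesssim\delta\lambda Q^{k-1}$.
\item[(c)] $\int n\,dt\lesssim1$ along every trajectory of $u$ in $\supp T$ or in $\Lambda_i$.
\item[(d)] On $[0,t_1]$ and for a non-initial carrier, $\|T-\bar T\|_{C^k}\lesssim\delta K^{k+1}$ for $k\le40N$. On $[0,t_3]$, $m\le CH+O(\delta n)$ and $\|\nabla T\|_{3/2}\le CH$, and all space-time derivatives of $a$ up to order $200(N+1)$ are bounded by $K^C$.
\end{enumerate}
\end{proposition}

\begin{proof}
In Steps 1--4 we assume that (a) and (b) hold at time $t_1$, with $|\theta-\bar\theta|\lesssim\eps$ at that time. For an initial carrier this is clear, since by (C0) each column meets $\cT_0$ in a set of measure $O(L)$. We work on an interval starting at $t_1$ on which $\supp\theta\subset\Psi(t,\cR_{7/4})$ and
\begin{equation}\label{eq:boot}
\begin{gathered}
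\|\tilde y\|_Y+\|e\|_\infty\le L,\qquad|\theta-\bar\theta|\le L(1+\delta\lambda),\\
\|\nabla\tilde y\|_Y+\|\nabla e\|_\infty\le K^{-1/8},\qquad|\nabla\theta|\le K\delta\lambda .
\end{gathered}
\end{equation}
Since (a) and (b) improve these bounds, a continuity argument and Lemma~\ref{lem:loc} will give them up to time $t_3$. By \eqref{eq:u},
\[
u-\bar u-u^a=\big(I\tilde\omega,\ I\tilde q+I^2(e+\theta-\zeta\bar\theta)\big).
\]
We have $|(1-\zeta)\bar\theta|\lesssim L\delta\lambda$ and $1+\delta\lambda\lesssim\lambda/K$. Hence \eqref{eq:boot} implies $|u-\bar u|\lesssim\delta$ and
\begin{equation}\label{eq:cons}
\begin{gathered}
\int|\theta-\zeta\bar\theta|\,dz\lesssim Ln/K,\qquad\|\theta-\zeta\bar\theta\|_{3/2}\lesssim LK^{-2/3}\le\eps,\\
|u-\bar u-u^a|\lesssim L(1+n/K),\qquad|\nabla(u-\bar u)|\lesssim K^{-1/8}+\delta Kn .
\end{gathered}
\end{equation}
Call a trajectory of $u$ \emph{old} if it meets the support of $\bar T$ or of $\bar T+e$. By Lemma~\ref{lem:geo}(a), it stays within $O(\delta K)$ of a tame trajectory in $\supp\bar T$, and $u^a=0$ on it.

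\textit{Step 1 (Time integral of $n$).}
Let $P$ be old or lie in $\Lambda_i$. Divide time into intervals of length $H^{-2}$. By Lemma~\ref{lem:geo}(c) we need only consider those on which $(t,P_1)$ meets $\cZ$. There $P$ stays over $\cZ^\circ$, so $|u^a|\lesssim L$. Let $\bar P$ be the trajectory of $\bar u$ with the same starting point. As long as $\int n\,dt\le K$, \eqref{eq:cons} gives $|P-\bar P|\lesssim L$. By \eqref{eq:n} it thus suffices to show that
\[
\big|\{(t,\alpha)\colon|\Gamma_1(t,\alpha)-\bar P_1(t)|\lesssim L\}\big|\lesssim L .
\]
If $P$ is old, this follows from \eqref{eq:sep} and Lemma~\ref{lem:sub}, applied for fixed $\alpha$.

Let $P$ lie in $\Lambda_i$. The distance $d(\alpha)=|\Gamma(t,\alpha)-\bar P(t)|$ changes at most by a factor $2$ on the interval. Since $|\bar\omega|\ge\kappa$ near the layer, $g=\Gamma_1-\bar P_1$ satisfies
\[
|g|+|g_t|\gtrsim d(\alpha)\gtrsim|g_t|+|g_{tt}| .
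\]
By Lemma~\ref{lem:sub}, the times in question have measure $O(\min\{1,L/d(\alpha)\})$. By (C4), $d(\alpha)\gtrsim|\alpha-\alpha'|$, where $\alpha'$ minimizes $d$. Integration in $\alpha$ gives $O(L|\log L|)=O(L)$. This proves (c).

\textit{Step 2 (The old temperature).}
On old trajectories $D_te=-(u-\bar u)\cdot\nabla\bar T$ and $|D_tW|\le(C\bar m+O(\delta))W$. Let $f=|e|/W$, and let $f^*(t)$ be its supremum up to time $t$. Lemma~\ref{lem:loc}(b), Lemma~\ref{lem:wkb}, \eqref{eq:Rq} and \eqref{eq:cons} give $\|\tilde y\|_Y\le CBf^*+O(\eps)$. Therefore
\[
D_tf\le(C\bar m+O(\delta))f+C(\bar m+B)f^*+O(\eps+Ln/K).
\]
Lemma~\ref{lem:gron} and Step 1 yield $\|e\|_\infty+\|\tilde y\|_Y\lesssim\eps$. Consequently
\begin{equation}\label{eq:verr}
|u-\bar u-u^a|\lesssim\eps+Ln/K .
\end{equation}

\textit{Step 3 (Trajectories in the tube).}
Along a trajectory $P$ of $u$ in $\cT_t$, \eqref{eq:verr} and Step 1 give
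\begin{equation}\label{eq:disp}
\int\lambda|u-\bar u|\,dt\lesssim\eps/L+\delta/K\lesssim K^{-1/2}.
\end{equation}
So the labels $(r,b)$ change by $O(K^{-1/2}/Q_1)$. This proves the statements on the supports.

Next, (C3) holds along $P$ with $H^C$ in place of $H$. Indeed, let $g$ be $\lambda$ or $Q/\lambda$, and let $g^\sharp$ be its running maximum along trajectories of $\bar u$. Then $g\le g^\sharp\le Hg$, and $g^\sharp$ does not decrease along these trajectories. By Lemma~\ref{lem:geo}(b) and its proof, $|\nabla\log g^\sharp|\lesssim\lambda/Q_1$. The assertion follows from \eqref{eq:disp}.

Since $D_t(\theta-\bar\theta)=-(u-\bar u)\cdot\nabla\bar\theta$, we now obtain $|\theta-\bar\theta|\lesssim\eps+\delta\lambda\eps+\delta^2/K$.

Along $P$, the vector $\nabla\varphi$ solves $k'=-(\nabla\bar u+A)^Tk$ with $|A|\lesssim\lambda|u-\bar u|/Q_1$. By Lemma~\ref{lem:prop}, \eqref{eq:cons} and Step 1, the propagator of $k'=-(\nabla u)^Tk$ is therefore $O(\lambda(t)/\lambda(s))$. In particular $|\nabla\theta|\lesssim\delta\lambda$.

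\textit{Step 4 (Higher derivatives).}
Since $n\lesssim1$ on $\supp\zeta$, we have $\|\nabla^ky^a\|_Y\lesssim\delta Q^{k-1}$ for $k=1,2$. So (b) holds for $k=1$. Let $k\ge2$ and assume (b) for lower orders. Put $f=|\nabla^k(\bar T+e)|/W$ and $M=\sup|\nabla^k\theta|/(\delta\lambda Q^{k-1})$.

Differentiate \eqref{eq:sys} $k$ times. Intermediate products containing a factor $y$ are $O(Q^{k-1})$ in $L^{3/2}$ by \eqref{eq:prod}. Products of two temperatures are bounded by $C\|T\|_\infty\|\nabla^kT\|_{3/2}$, by the Gagliardo--Nirenberg inequality. Lemmas~\ref{lem:loc}(b) and \ref{lem:geo}(c) give
\[
\|\nabla^ky\|_Y\le CBf^*+O\big(Q^{k-1}(1+M/K)\big).
\]
By \eqref{eq:Du} and \eqref{eq:cons}, on old trajectories
\begin{multline*}
D_tf\le\big(C\bar m+O(K^{-1/8}+\delta Kn)\big)f+C(\bar m+B)f^*\\
+O\big(Q^{k-1}(1+M/K+\delta n(1+M))\big).
\end{multline*}
As $Q$ does not decrease, Lemma~\ref{lem:gron} gives $f^*+\|\nabla^ky\|_Y\lesssim Q^{k-1}(1+M/K)$. Along trajectories in $\supp\theta$, Step 3 now gives
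\[
|\nabla^k\theta(t)|\lesssim\delta\lambda(t)^k+\int_{t_1}^t\frac{\lambda(t)^k}{\lambda(s)^k}\,\delta\lambda(s)\,Q(s)^{k-1}\big(1+M/K+\delta n(1+M)\big)\,ds .
\]
Since $\lambda(t)/\lambda(s)\lesssim Q(t)/Q(s)$, it follows that $M\lesssim1+M/K$. This proves (b). Interpolation between the orders $0$ and $2$ gives $\|\nabla\tilde y\|_Y+\|\nabla e\|_\infty\lesssim(\eps/L)^{1/2}=K^{-1/4}$, which completes (a).

\textit{Step 5 (The interval $[0,t_1]$).}
Put $(\tilde y,e)=a-\bar a-a^p$, and repeat Steps 2 and 4 with $\theta=0$, $n=0$ and $Q=K$. Now all trajectories meeting $\cE_t$ or $\supp T$ count as old, which is allowed by (C2). The equation for $e$ is
\[
D_te=-(u-\bar u-u^p)\cdot\nabla(\bar T+T^p)-R_T ,
\]
where $|\nabla T^p|\le1$ and the residuals are controlled by Lemma~\ref{lem:prep}. We obtain $\|\tilde y\|_Y+\|e\|_\infty\lesssim\eps$, and $\|\nabla^ky\|_Y+\|\nabla^ke\|_\infty\lesssim K^{k-1}$ for $1\le k\le80N$. By interpolation, $\|e\|_{C^k}\lesssim\delta K^k$ for $k\le40N$.

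The support of $T(t_1)$ is within $O(\delta K)$ of $\cE_{t_1}$. Let $\theta(t_1)$ be the part of $T(t_1)$ in the tube. Then the assumptions at time $t_1$ hold.

\textit{Step 6 (Proof of (d)).}
Only the last assertion remains. The induction in Step 4 uses no derivatives of $\bar a$ of high order. By \eqref{eq:data}, it can be carried to order $400(N+1)$ with $K^CQ$ in place of $Q$, first on $[0,t_1]$ and then on $[t_1,t_3]$. Time derivatives follow from \eqref{eq:sys} and the $L^\infty$ version of Lemma~\ref{lem:loc}(b).
\end{proof}

\begin{lemma}[Space-time derivatives]\label{lem:st}
Let $\hat a=a-\bar a$. For $t\ge t_*-1/(2H)$ and space-time derivatives of order $|\beta|\le18N$,
\[
|\partial^\beta\hat a|\lesssim L^{3/8-|\beta|},\qquad|\partial^\beta\nabla\hat y|+|\partial^\beta(D_tv-\bar D_t\bar v)|\lesssim L^{1/4-|\beta|}.
\]
\end{lemma}

\begin{proof}
Since $\delta K\le L^{3/8}$, Proposition~\ref{prop:stab} gives $\|\hat T\|_{C^k}\lesssim L^{3/8-k}$ on $[0,t_3]$ for $k\le40N$. The same bound for $\hat y$ follows from the $L^\infty$ version of Lemma~\ref{lem:loc}(b), by induction on $k$.

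We proceed by induction on the number $l$ of time derivatives, shrinking the time interval at each step. The bound for $\partial_t^l\hat T$ follows from $\partial_t\hat T=-u\cdot\nabla\hat T-\hat u\cdot\nabla\bar T$. For $\partial_t^l\hat y$ apply Lemma~\ref{lem:loc}(b) to $\chi_l\partial_t^l\hat y$, where $\chi_l$ is a cut-off in time. By the equation, the extra term $\chi_l'\partial_t^l\hat y$ has the form $F_0+\operatorname{div}F_1$ with $\|(F_0,F_1)\|_{C^k}\lesssim L^{3/8-l-k}$. This proves the first bound.

If $(\partial_t-\Delta)g=F_0+\operatorname{div}F_1$ with zero initial value, then $\|\nabla g\|_\infty\le C\sup\|(F_0,F_1)\|_{C^{1/8}}$. Applied to cut-offs of $\partial^\beta\hat y$, this gives the bound for $\partial^\beta\nabla\hat y$. The bound for the acceleration follows from \eqref{eq:Du} and $D_tv=v_t-vw_z+w\omega$.
\end{proof}

\subsection{The flow near the target}
With $\sigma=\bar\omega(t_*,\gamma(t_*))$ we introduce the variables
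\[
s=\frac{t-t_*}\tau,\qquad\xi=\iota\,\frac{x-\gamma_1(t)}L+\frac{s^4}{12},\qquad\eta=\iota\sigma\,\frac{z-\gamma_2(t)}h+\frac{s^3}3 .
\]

\begin{proposition}[Prescribing the force]\label{prop:force}
Let $f\in C^\infty(\R)$ vanish on $[\xi_e,\infty)$ for a constant $\xi_e$, and let its derivatives up to order $200N+1$ be $O(1)$. Then there is an admissible profile, linear in $f$, with the following property. In any region $|s|,|\xi|,|\eta|\lesssim1$, $\xi\ge-S^6$, the trajectories of $u$ satisfy
\begin{equation}\label{eq:ode}
\xi'=\eta+E_1,\qquad\eta'=f(\xi)+s^2+E_2,\qquad|\partial^\beta_{\xi,\eta}E|\lesssim\tau^{1/2}\quad(|\beta|\le18N).
\end{equation}
In the columns of this region, every point of $\supp\theta$ satisfies $\xi\le\xi_e+o(1)$ or $|z-\Gamma_2(t_*,0)|\gtrsim1$.
\end{proposition}

\begin{proof}
\textit{Step 1 (The field of the fold).}
In these columns $\zeta=0$, and
\[
\iota\big(x-\Gamma_1(t,\alpha)\big)=L\xi-F(t,\alpha).
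\]
By Lemma~\ref{lem:geo}(c), only labels with $|F|\lesssim L$ matter. Fix $C$ so large that $F_{\alpha\alpha}\le-1/(2H)$ for $|\alpha|\le H^{-C}$. By (C5), the other relevant labels have $|F_\alpha|\gtrsim1$. They contribute a set of measure $O(L)$ to the column, at a distance $\gtrsim1$ from $\Gamma(t_*,0)$.

On $|\alpha|\le H^{-C}$, the function $F(t,\cdot)$ has its maximum at some $\alpha(t)=O(\tau)$. By (C5) this maximum is $O(\tau^D)=O(L\tau^2)$. Put $\alpha=\alpha(t)+(2L/|F_{\alpha\alpha}(t_*,0)|)^{1/2}\nu$. For the relevant labels $\nu=O(1)$ and $-F/L=\nu^2+O(\tau)$. In particular $\delta n\lesssim\delta L^{-1/2}=\tau^{-2}$.

Parametrize this part of the column by $z=\Gamma_2(t,\alpha)$. Let $b_*=\iota L\varphi_x$, evaluated at time $t_*$ at $\Gamma(t_*,0)$. Then $|b_*|=|\partial_\alpha\Gamma(t_*,0)|\in[1/H,H]$. Taylor's formula and Lemma~\ref{lem:geo}(b) give
\[
\varphi=b_*(\xi+\nu^2)+O(\tau).
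\]
As $\tau^2\delta L^{-1/2}=1$, at heights $z=\gamma_2(t_*)+O(\tau)$ we obtain
\begin{equation}\label{eq:abel}
\frac{\iota\sigma\tau^2}L\,I^2\bar\theta=c_*\int_\R\Theta\big(b_*(\xi+\nu^2)\big)\,d\nu+O(\tau).
\end{equation}
Here $c_*$ does not depend on $\Theta$, and $1\lesssim|c_*|\lesssim1$ because $\mathcal G$ does not vanish on the layers.

\textit{Step 2 (The profile).}
For $\xi\ge-S^6$ put
\[
\Theta(b_*\xi)=-\frac1{\pi c_*}\int_0^\infty f'(\xi+\nu)\,\nu^{-1/2}\,d\nu .
\]
By Abel's inversion formula, the main term in \eqref{eq:abel} then equals $f(\xi)$ for these $\xi$. Cut this function off on $[-S^6-1,-S^6]$, and cancel its moments by adding a combination of $5N+1$ fixed bumps translated to the same interval. The profile is admissible, and $\Theta(b_*\xi)=0$ for $\xi\ge\xi_e$. With Proposition~\ref{prop:stab}(a) this proves the statement on $\supp\theta$.

\textit{Step 3 (The errors).}
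By definition,
\[
E_1=\frac\iota h\big(v-\bar v(\gamma)-\sigma(z-\gamma_2)\big),\qquad E_2=\frac{\iota\sigma\tau^2}L\big(w-\bar w(\gamma)\big)-f(\xi).
\]
Here $u^a=0$. Proposition~\ref{prop:stab}(a) gives $|v-\bar v|\lesssim\eps$ and $|w-\bar w-I^2\bar\theta|\lesssim\eps\tau^{-2}$. With \eqref{eq:abel} and a Taylor expansion of $\bar u$ we get $E=O(\tau)$.

By Proposition~\ref{prop:stab}(b), $|\partial_x^kv|\lesssim L^{1-k}$ and $|\partial_x^kw|\lesssim\tau^{-2}L^{1-k}$ for $1\le k\le40N$. Hence $\partial_\xi^kE_1=O(\tau)$ and $\partial_\xi^kE_2=O(1)$. Interpolation gives $\partial_\xi^kE_2=O(\tau^{1/2})$ for $k\le20N$.

Finally $\partial_\eta E_2=-\partial_\xi E_1$ and $\partial_\eta E_1=\omega/\sigma-1=O(\tau)$. By Lemma~\ref{lem:st}, the $(\xi,\eta)$-derivatives of $\omega$ of order $1\le k\le18N$ are $O(h+L^{5/4}\tau^{-k})=O(\tau)$.
\end{proof}

\section{The next carrier}\label{sec:next}

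\begin{proposition}[Induction step]\label{prop:step}
Let a $(K,N)$-carrier with $K\ge K_0(N)$ be given. Let $N'\in\{N,N+1\}$, and define $K'$ by $(2N'-\frac12)\log K'=S$. Then there is an admissible profile such that the solution $a$ of Section~\ref{sec:ins} belongs to a non-initial $(K',N')$-carrier, and $\|\partial_xw(t_*)\|_\infty\ge cK^{1/4}$.
\end{proposition}

\begin{proof}
Primes on parameters refer to $(K',N')$. We have $K'e^S=1/L'$ and, for every fixed $C$,
\begin{equation}\label{eq:scales}
K^C\le H',\qquad CH\le B' .
\end{equation}
Take $f_{\mathbf c},\Xi_{\mathbf c},A,\xi_e,\xi_1,\xi_*,s_*,\alpha_*$ from Lemma~\ref{lem:model} with the order $D'$, and restrict $\mathbf c$ to a small fixed ball. Modify $f_{\mathbf c}$ on $\xi\le-S^3$ so that $0\le f_{\mathbf c}'\le1$ there and $f_{\mathbf c}$ is constant for $\xi\le-S^3-1$. Proposition~\ref{prop:force} gives solutions which depend continuously on $\mathbf c$. The bound for $\partial_xw$ follows from \eqref{eq:ode} and $f_{\mathbf c}'(-1)=1$.

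Let $\xi_0(s)=-A-s^2-2$ and $\nu_\pm=\frac12\big(\xi-\xi_0\pm(\eta-\xi_0')\big)$. In the \emph{linear zone} $-S^3\le\xi\le0$, system \eqref{eq:ode} becomes
\[
\nu_\pm'=\pm\nu_\pm+\tfrac12(E_1\pm E_2).
\]

\textit{Step 1 (Stretching).}
For $E=0$ consider the reference solution $(\nu_+,\nu_-)=(0,e^{-s-S})$. Backward in time it reaches $\xi=0$ about $2\log S$ time units before $-S$, with a speed comparable to $S^2$. It then crosses $[0,\xi_e]$, and at earlier times
\[
|\xi-s^4/12|\le CS^3|s|,\qquad|\eta-s^3/3|\le CS^3 .
\]
Let $s_1=-H^{C_1}$, where $C_1$ will be fixed in Step 4.

Consider on $[s_1,s_*+1]$ the solutions of \eqref{eq:ode} which start within $\tau^{1/4}$ of the reference solution, together with the tangent vector which equals $(1,0)$ at $s_1$. Up to time $-S$ the flow has derivatives $O(1)$ and differs by $O(\tau^{1/2})$ from the flow for $E=0$. While the slope $\mathsf p$ of the tangent vector is bounded, it satisfies
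\[
\mathsf p'=f_{\mathbf c}'(\xi)-\mathsf p^2+O(\tau^{1/2}),
\]
and the $\xi$-component has logarithmic derivative $\mathsf p+O(\tau^{1/2})$. Thus $|\mathsf p|\le CS^{-2}$ on entering the linear zone. From time $-S$ on, and while the solution is in this zone, $\mathsf p=1+o(1)$ and $|\nu_-|\le2e^{-s-S}+\tau^{1/3}$.

A solution which leaves the zone through $\xi=-S^3$ never returns, since its velocity and acceleration are negative. It stays in $\xi\ge-S^6$. With a large constant $s_0$, there are thus three cases.
\begin{enumerate}
\item The solution stays in $\xi<0$. Then $0\le f_{\mathbf c}'\le1$ along it, and $-\tau^{1/3}\le\mathsf p\le1+\tau^{1/3}$.
\item It returns to $\xi=0$ at a time $s\le-s_0$. Its speed then is $A+(s-1)^2+1-2\nu_-+E_1$, and it remains above $s^2/2$. So $[0,\xi_e]$ is crossed in time $Cs_0^{-2}$, with $\mathsf p\in[1/2,2]$. Afterwards $-\tau^{1/3}\le\mathsf p\le2$, and $\mathsf p\le1$ after one more unit of time.
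\item It returns to $\xi=0$ at a time $s\ge-s_0$. Then the solution and its tangent direction are within $o(1)$ of those of some $\Xi_{\mathbf c}(\cdot,\alpha)$ for the remaining bounded time. In particular $\xi\le\xi_2$ for a constant $\xi_2$.
\end{enumerate}
Put
\[
\cZ'=\{-s_0\le s\le s_*+1,\ \xi_1\le\xi\le\xi_2\},\qquad Q'=K'\exp\min\{S,(s+S)_+\}.
\]
By these cases and Lemma~\ref{lem:model}(i), outside $\cZ'$ the tangent vector has positive $\xi$-component and bounded slope. Its length $l$ satisfies $c\le l(\tilde s)/l(s)\lesssim Q'(\tilde s)/Q'(s)$ for $s\le\tilde s$. A solution which comes near $\cZ'$ has left the linear zone at a time $s\ge-C$, and so $l\ge ce^S$ there.

\textit{Step 2 (Shape of the stretched curve).}
Consider the initial points obtained by shifting the reference point at $s_1$ by $\varkappa$ in the $\xi$-direction, where $|\varkappa|\le\tau^{1/4}$. Then $\nu_+(-S)=\beta\varkappa+O(\tau^{1/2})$ for some $\beta$ with $1\le\beta\lesssim1$.

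Continue with the equations of the linear zone, with $E$ cut off far outside the range used above. Then $\partial_\varkappa\nu_+=\beta e^{s+S}(1+o(1))$. Hence there is a unique $\varkappa_0$ with $\nu_+(s_*+1)=0$. It is continuous in $\mathbf c$, and both $\varkappa_0$ and $\nu_+$ along this solution are $O(\tau^{1/2})$.

Put $\alpha=\beta e^S(\varkappa-\varkappa_0)$. For bounded $\alpha$ and $k\ge2$, the derivative $\partial_\alpha^k\nu_\pm$ is $O(e^{-2S})$ at time $-S$. By induction on $k$, it solves the variational equation with a source $O(\tau^{1/2}e^{2s})$, so it is $O(\tau^{1/2}e^s)$. Likewise $\partial_\alpha\nu_-=O(e^{-S}+\tau^{1/2}e^s)$. Thus $(\nu_+,\nu_-)=(\alpha e^s,0)+o(1)$ with derivatives, at any fixed time so early that these solutions are still in the linear zone. Continuous dependence on bounded time intervals gives
\begin{equation}\label{eq:conv}
(\xi,\eta)(s,\alpha)=(\Xi_{\mathbf c},\partial_s\Xi_{\mathbf c})(s,\alpha)+o(1)\quad\text{in }C_\alpha^{D'+2},
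\end{equation}
uniformly in $\mathbf c$ and for bounded $s\le s_*+1$ and $\alpha$. We denote these trajectories of $u$ by $P(t,\alpha)$.

\textit{Step 3 (Choice of $\mathbf c$ and of the new target).}
For $s$ near $s_*$ let $t^\sharp=t_*+\tau s$. Let $\gamma'$ be the trajectory in $\Lambda_i$ which at time $t^\sharp$ has the same horizontal position and velocity as $P(\cdot,\alpha_*)$. Since $|\omega|\ge\kappa$ in the layers, it exists, is unique, and satisfies $\gamma'(t^\sharp)=\Gamma(t_*,0)+O(\tau)$. Define
\[
\tilde F(t,\alpha)=-\iota\big(P_1(t,\alpha)-\gamma_1'(t)\big)+\frac{L'(t-t^\sharp)^4}{12\tau'^4}.
\]
By \eqref{eq:layers}, (C1) and Lemma~\ref{lem:st}, $-C\le\tilde F_{tt}\le-\kappa$. Moreover
\[
\tilde F(t^\sharp,\alpha)=-L\big(\xi(s,\alpha)-\xi(s,\alpha_*)\big),\qquad\tilde F_t(t^\sharp,\alpha)=-h\big(\xi_s(s,\alpha)-\xi_s(s,\alpha_*)\big).
\]
So $\tilde F(\cdot,\alpha)$ has its maximum at $t^\sharp+h\hat t(\alpha)$ with $|\hat t|\le C$. We write this maximum as
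\[
F^*(\alpha)=\tilde F(t^\sharp,\alpha)+h^2G(\alpha).
\]

To estimate $G$, measure time and space in units of $L$, and $\alpha$ in units of $\tau$. In these units Lemma~\ref{lem:st} shows that the derivatives of $u$ and $D_tv$ of positive order are $O(L^{1/4})$, while the time interval has length $C/\tau$. With \eqref{eq:conv}, the derivatives of $P$ are therefore $O(1)$. Hence the derivatives of $\tilde F_{tt}$ of order $k\ge1$ with respect to $((t-t^\sharp)/h,\alpha)$ are $O(L^{1/4}\tau^{-k})$. They are thus at most $C\tau^{-(k-4N)_+}$.

Bounds of this form are preserved by the chain rule and the implicit function theorem, so they hold for $\hat t$ and $G$. Since $h^2/L=\tau^{16N+2}$ and $D'\le16N+22$,
\[
F^*(\alpha)/L=-\Xi_{\mathbf c}(s,\alpha)+\Xi_{\mathbf c}(s,\alpha_*)+o(1)\quad\text{in }C^{D'},
\]
with an error continuous in $(\mathbf c,s)$. By Lemma~\ref{lem:model}(iii) and Brouwer's theorem there is $(\mathbf c,s)=(0,s_*)+o(1)$ with
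\[
\Xi_{\mathbf c}(s,\alpha_*)=\xi_*,\qquad\partial_\alpha^kF^*(\alpha_*)=0\quad(1\le k<D').
\]
We fix this choice. Note that $F^*(\alpha_*)=\hat t(\alpha_*)=0$.

By Lemma~\ref{lem:model}(ii) there is a small constant $\varrho$ such that for $|\alpha-\alpha_*|\le\varrho$
\[
-CL|\alpha-\alpha_*|^{D'}\le F^*\le0,\qquad F^*_{\alpha\alpha}\le0 .
\]
At $(s_*,\alpha_*)$ we have $\partial_\alpha\Xi_0=0$, and hence $\partial_\alpha\partial_s\Xi_0\ne0$. So $|\hat t_\alpha|\ge c$ and $G_{\alpha\alpha}\ge c$ for these $\alpha$, and $\tilde F_{\alpha\alpha}(t^\sharp,\alpha)\le-ch^2$.

For bounded $\alpha$ and $|t-t^\sharp|\ge Ch$ we have $|\tilde F_t|\ge h$. For $|t-t^\sharp|\le Ch$, the functions $\tilde F$ and $\tilde F_\alpha$ differ by at most $Ch^2$ from their values at $t^\sharp$. If also $|\alpha-\alpha_*|\ge\varrho$, Lemma~\ref{lem:model}(ii) gives $|\tilde F|+|\tilde F_\alpha|\ge cL$. By \eqref{eq:scales}, $\tilde F$ has all the properties in (C5) around $(t^\sharp,\alpha_*)$.

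\textit{Step 4 (The past of the new tube).}
Let $P$ be one of the trajectories of Step 1, and let $t_1'=t_*+\tau s_1$. We claim that $\int_{t_1}^{t_1'}n\,dt\lesssim1$ along $P$.

Go backward from $t_1'$, as long as this integral is at most $K$. The target is tame, and $u^a=0$ in $\Lambda_j$. Hence Lemma~\ref{lem:geo}(a) and \eqref{eq:verr} give $|P-\gamma|\lesssim h$, and then $|\frac d{dt}(P_1-\gamma_1)|\lesssim h$. So $\xi=s^4/12+O(|s|)$ along $P$, with an exponent of $H$ which does not depend on $C_1$.

We have $\iota(\Gamma_1-P_1)=F-L\xi$. Where $F\le0$, this is less than $-\ell$ if $C_1$ is large. On the rest of $\cP$, (C5) and Lemma~\ref{lem:sub} apply, because $L\xi$ is $O(L\tau^{-4})$ in $C^1_t$. They show that $\{|\Gamma_1-P_1|\le\ell\}$ has measure $O(L)$. Lemma~\ref{lem:geo}(c) proves the claim.

\textit{Step 5 (Verification).}
Exchange $i$ and $j$, so that $\iota$ changes sign. Put
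\[
t_2'=t_*-\tau(s_0+1),\qquad t_*'=t^\sharp,\qquad t_3'=t_*+\tau(s_*+1),
\]
and $\Psi'(t_1',r,b)=P(t_1',\alpha_*)+(Lr/\beta,\ \beta b/L)$. The new tube consists of trajectories from Step 1, and $\Gamma'(t,\alpha)=P(t,\alpha_*+\iota\alpha)$. By \eqref{eq:scales}, factors $K^C$ are harmless.

Condition (C0) is clear, (C3) was shown in Step 1, and (C5) in Step 3. Condition (C1) follows from Proposition~\ref{prop:stab}(d), \eqref{eq:data} and Lemma~\ref{lem:st}.

For (C2), a trajectory with $\int n\,dt\lesssim1$ is tame for the new parameters, by Proposition~\ref{prop:stab}(d) and \eqref{eq:scales}. This covers $\supp T$ and $\gamma'$ by Proposition~\ref{prop:stab}(c), and the new tube by Step 4. On $[t_1',t_3']$ the new tube is within $O(\tau)$ of $\gamma(t_*)$. By \eqref{eq:sep} and Proposition~\ref{prop:stab}(a), its distance from $\supp T$ is $\gtrsim1$. The two heights in (C2) have changed by $O(\tau)$.

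In (C4), everything except \eqref{eq:sep} follows from Step 1 and \eqref{eq:conv}, with a constant $\alpha_0'$. Let $\Gamma'(t,\alpha)$ lie over $\cZ'^+$. Its horizontal position and velocity are within $O(\tau)$ of those of $\Gamma(t_*,0)$. So the old condition \eqref{eq:sep} implies the new one for the support of $\bar T+e$. A point of $\supp\theta$ at horizontal distance at most $cL$ has $\xi\ge(\xi_e+\xi_1)/2$. By Proposition~\ref{prop:force}, its height differs from $\Gamma_2(t_*,0)$ by $\gtrsim1$. Since $|\omega|\ge\kappa$ in $\Lambda_i$, the horizontal velocities differ by $\gtrsim1$ as well.
\end{proof}

\section{Blow-up in finite time}\label{sec:blow}

\begin{lemma}[The first carrier]\label{lem:first}
For every $N\ge20$ and all large $K$ there is an initial $(K,N)$-carrier.
\end{lemma}

\begin{proof}
Take $\bar u=(v^0,0)$, $\bar T=0$, $(i,j)=(1,2)$, $t_1=t_2=0$ and $t_3=t_0$. Fix $t_*>0$ so small that $v^0(t_*,z_1)=v^0(t_*,\tilde z)$ for some $\tilde z$ with $|\tilde z-z_2|\le\kappa/2$. Put
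\begin{gather*}
\gamma(t)=\Big(\int_{t_*}^tv^0(t',\tilde z)\,dt',\ \tilde z\Big),\\
\Psi(t,r,b)=\Big(g(r)-b+\int_{t_*}^tv^0(t',z_1+r)\,dt',\ z_1+r\Big).
\end{gather*}
Here $\alpha=r$ and $\alpha_0=3/H$. For any $g$ we have $F_t(t_*,0)=0$, $F_{tt}\le-\kappa$ and $|F_{t\alpha}|\ge\kappa$. Choose $g$ so that $\max_tF(t,\alpha)=0$ for all small $\alpha$. Its derivatives are bounded uniformly in $K$, and
\[
F=-\big(t-t(\alpha)\big)^2F_1,\qquad c\le F_1\le C,\qquad t(0)=t_*,\qquad|t'(0)|\ge c .
\]
This gives (C5) and $g'(0)=0$. Hence $|\partial_r\Psi_1|\ge c$ at $t=0$. We make this derivative positive, if necessary, by replacing $(r,b)$ with $(-r,-b)$. The other conditions are immediate for large $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $t_0$ is as small as in Section~\ref{sec:pre}. Choose $N_1\ge20$ with $\vartheta(2N_1+\frac12)<N_1$, and take an initial $(K_1,N_1)$-carrier with $K_1$ large. Apply Proposition~\ref{prop:step} repeatedly. At each step take $N'=N+1$ if the corresponding $K'$ is at least $K_0(N+1)$, and $N'=N$ otherwise. Then $K_{l+1}\ge2K_l$, $K_l\ge K_0(N_l)$ and $N_l\to\infty$.

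Let $T_0^l$ be the initial temperature after $l$ steps. The initial velocity is always $v_0$. By construction and Lemma~\ref{lem:prep},
\[
\|T_0^1\|_{C^\vartheta}\lesssim\delta_1L_1^{-\vartheta},\qquad\|T_0^l-T_0^{l-1}\|_{C^{N_l-3}}\le1/K_l\quad(l\ge2).
\]
So $T_0^l$ converges in $C^\infty$ to some $T_0$, and $\|T_0\|_{C^\vartheta}<\eps_0$ if $K_1$ is large. Trajectories move vertically by at most $\kappa$, so all supports lie in $\{\min_i|z-z_i|\le5\kappa\}$.

Suppose that the solution with data $(v_0,T_0)$ were smooth on $[0,t_0]$. By Lemma~\ref{lem:loc}, the solutions with data $(v_0,T_0^l)$ would then be bounded in $C^2$ on $[0,t_0]$, uniformly for large $l$. This contradicts $\sup|\partial_xw^l|\ge cK_l^{1/4}$, where $c$ depends only on $C_0$. Hence $t_{\max}\le t_0$. The remaining assertions follow from Lemma~\ref{lem:loc}(a), since $\nabla v=(-q-IT,\omega)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:3D}]
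Extend the solution of Theorem~\ref{thm:main} constantly in $x_2$, with zero second velocity component. Smooth solutions of the three-dimensional system are unique by the $L^2$ estimate for differences, in which the viscosity absorbs the terms containing $w$ and the hydrostatic pressure.
\end{proof}

\section{Some auxiliary results}\label{sec:aux}

\begin{lemma}[Gr\"onwall inequality along tame curves]\label{lem:gron}
Consider a family of curves on $[t',t'']\subset[0,1]$ with $\int_J\bar m\,dt\le B|J|+2/B$ for all intervals $J$. Let $f\ge0$ be bounded on the family, and let $f^*(t)$ be its supremum over all curves and all times up to $t$. Assume that along each curve
\[
f'\le(C\bar m+g_1)f+C(\bar m+B)f^*+g_2,\qquad\int|g_1|\le1,\quad\int|g_2|\le M .
\]
Then $f^*(t'')\le H\big(f^*(t')+M\big)$.
\end{lemma}

\begin{proof}
Use at most $C'B$ intervals of length at most $2/(C'B)$, with $C'$ large. On each of them $\int(C\bar m+|g_1|)\le2$ and $e^2\int C(\bar m+B)\le1/2$. So $f^*+M$ grows at most by the factor $4e^2$, and $(4e^2)^{C'B}\le H$.
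\end{proof}

\begin{lemma}[Sublevel sets]\label{lem:sub}
Let $g$ be a $C^2$ function on an interval or rectangle of diameter $O(1)$, with $|\nabla g|+|\nabla^2g|\lesssim d$, and let $\|\tilde g\|_{C^1}\lesssim d/K$. Then the set where $|g+\tilde g|\le\ell$ and $|g|+|\nabla g|\gtrsim d$ has measure $O(\ell/d)$.
\end{lemma}

\begin{proof}
Divide the domain into $O(1)$ cells of side $H^{-C}$. If $C$ is large, then on each cell meeting the set either $|g+\tilde g|\gtrsim d$ throughout, or one partial derivative of $g+\tilde g$ has modulus $\gtrsim d$ throughout.
\end{proof}

\begin{lemma}[Propagators]\label{lem:prop}
Let $A(t)$ be $2\times2$ matrices with $\int|A|\lesssim1$ and $\int|\operatorname{tr}A|\le1$. Assume that the length $\lambda>0$ of one solution of $k'=Ak$ satisfies $\lambda(s)\lesssim\lambda(t)$ for $s\le t$. If $\int|\tilde A|\lesssim K^{-1/8}$, then the propagator of $A+\tilde A$ from $s$ to $t$ is $O(\lambda(t)/\lambda(s))$.
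\end{lemma}

\begin{proof}
In the orthonormal frame attached to this solution, the propagator of $A$ is triangular. Its diagonal entries are $\lambda(t)/\lambda(s)$ and, up to a bounded factor, the reciprocal. The remaining entry is at most
\[
C\int_s^t|A(t')|\,\frac{\lambda(t)\lambda(s)}{\lambda(t')^2}\,dt'\lesssim\frac{\lambda(t)}{\lambda(s)} .
\]
The perturbation $\tilde A$ is handled by Gr\"onwall's inequality.
\end{proof}

\begin{lemma}[The model equation]\label{lem:model}
Let $D\ge4$ be even. There are positive constants $A,s_*,\alpha_*$ and $\xi_e<\xi_1<\xi_*$, and a smooth family $f_{\mathbf c}$, for $\mathbf c$ near $0\in\R^{D-1}$, with
\[
f_{\mathbf c}(\xi)=\xi+A\quad(\xi\le0),\qquad f_{\mathbf c}(\xi)=0\quad(\xi\ge\xi_e),
\]
such that the following holds. Let $\Xi_{\mathbf c}(s,\alpha)$ be the solution of $\Xi_{ss}=f_{\mathbf c}(\Xi)+s^2$ which equals $-A-s^2-2+\alpha e^s$ for $s$ near $-\infty$. Then
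\begin{enumerate}
\item[(i)] $\partial_\alpha\Xi_0>0$ whenever $s\le s_*+1$ and $\Xi_0\le\xi_1$;
\item[(ii)] $\Xi_0(s_*,\cdot)-\xi_*$ has a zero of order $D$ at $\alpha_*$, with positive $D$-th derivative, and its other zeros are simple;
\item[(iii)] the map $(\mathbf c,s)\mapsto\big(\partial_\alpha^k\Xi_{\mathbf c}(s,\alpha_*)\big)_{0\le k<D}$ has invertible differential at $(0,s_*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The notation in this proof is independent of the rest of the paper.

\textit{Step 1 (Arrival times).}
Take $A=\mu^{-2}$ and use $\mu\xi$ as the new variable $\xi$. The equation becomes $\xi''=V'(\xi)+\mu s^2$, where $V=\frac12(\xi+1/\mu)^2+1$ for $\xi\le0$. We are free to choose $V>0$ on $\xi>0$.

Solutions with $\alpha\le0$ stay in $\xi<0$. A solution with $\alpha>0$ reaches $\xi=0$ at a time $\sigma+1$, with speed $1/\mu+\mu(\sigma^2+1)$. The map $\alpha\mapsto\sigma$ is a decreasing diffeomorphism of $(0,\infty)$ onto $\R$. For $\xi\ge0$, the arrival time $t(\xi,\sigma)$ and the energy $E=\frac12(\xi')^2-V$ satisfy
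\begin{equation}\label{eq:tE}
\begin{gathered}
\partial_\xi t=\big(2(E+V)\big)^{-1/2},\qquad\partial_\xi E=\mu t^2,\\
t(0,\sigma)=\sigma+1,\qquad E(0,\sigma)=\sigma^2+\tfrac12\mu^2(\sigma^2+1)^2 .
\end{gathered}
\end{equation}
In particular these solutions never turn back. With $s_*=t(\xi_*,1)$, it suffices to achieve the following for $\sigma\le s_*+1$.
\begin{enumerate}
\item[(i$'$)] $t_\sigma>0$ for $0\le\xi\le\xi_1$.
\item[(ii$'$)] $t_\sigma(\xi_*,\cdot)$ has exactly two zeros. One is $\sigma=1$, of order $D-1$ and with negative leading coefficient. The other is simple.
\item[(iii$'$)] $\mathbf c\mapsto\big(\partial_\sigma^kt(\xi_*,1)\big)_{1\le k<D}$ has invertible differential.
\end{enumerate}
Indeed, $\Xi$ is determined by $t(\Xi,\sigma)=s$ where $\Xi\ge0$, and the two critical values of $t(\xi_*,\cdot)$ are different.

\textit{Step 2 (The case $\mu=0$).}
Consider \eqref{eq:tE} with $\mu=0$ and piecewise smooth $V$. Then $t_\sigma\ge1$ for $\sigma\le0$, and
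\[
t_\sigma(\xi,e^y)=1-\int_0^\xi k\big(y-\tfrac12\log V\big)\frac{d\xi'}{\sqrt2\,V},\qquad k(y)=\frac{e^y}{(1+e^{2y})^{3/2}} .
\]
Here $\int k=1$, and $\hat k(\nu)=\frac12\mathrm B\big(\frac{1-i\nu}2,1+\frac{i\nu}2\big)$ has no zeros. Given a smooth $m>0$ and $R,m_0>0$, let
\[
V=e^{2y}\quad\text{at}\quad\xi=\sqrt2\int_{-R}^ym(y')e^{2y'}dy',\qquad|y|\le R .
\]
Let $\xi_e$ be the value of $\xi$ for $y=R$. Put $V=1$ beyond $\xi_e$, and $\xi_*=\xi_e+\sqrt2m_0$. Then
\[
t_\sigma(\xi_e,e^y)=1-k*(m1_{[-R,R]})(y),\qquad t_\sigma(\xi_*,e^y)=t_\sigma(\xi_e,e^y)-m_0k(y).
\]

Choose a smooth $G<k$, equal to $-1$ outside a compact set, with exactly two zeros: a zero of order $D-1$ at $0$ with positive leading coefficient, and a simple zero at $1$. Since $\hat k\ne0$, the Schwartz function $G+1-k$ can be approximated uniformly, with $D$ derivatives, by $k*b$ with $b\in C_c^\infty$. By linear independence there are $b_0,\dots,b_{D-2}\in C_c^\infty$ with $(k*b_j)^{(l)}(0)=\delta_{jl}$ for $l\le D-2$ and $\int b_je^{2y}dy=0$. Put
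\[
m=1+m_0\Big(b-1+\sum_j\mathbf c_jb_j\Big),
\]
with $m_0$ so small that $m\ge1/2$. Then $\xi_e$ does not depend on $\mathbf c$.

For $R=\infty$, the two functions $t_\sigma(\xi_e,e^y)/m_0$ and $t_\sigma(\xi_*,e^y)/m_0$ are as close as we wish to $k-G\ge c>0$ and to $-G$. A small adjustment of $\mathbf c$ gives (ii$'$) and (iii$'$). Truncation at a large $R$ increases both functions and changes them little on compact sets. After another adjustment of $\mathbf c$, (ii$'$) and (iii$'$) persist. So does $t_\sigma>0$ for $\xi\le\xi_e$, since $t_\sigma$ is monotone in $\xi$.

\textit{Step 3 (Small $\mu$).}
Use cut-offs on $[0,\mu]$ and $[\xi_e-\mu,\xi_e]$ to join $V$ smoothly to its prescribed values. It keeps a positive lower bound independent of $\mu$. Hence, as $\mu\to0$, the solutions of \eqref{eq:tE} converge to those of Step 2, with all derivatives in $(\sigma,\mathbf c)$ and locally uniformly in $\sigma$.

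There is $\sigma_0$, independent of $\mu$, such that $t<0$ on $[0,\xi_*]$ for $\sigma\le-\sigma_0$. For these $\sigma$, the differentiated system \eqref{eq:tE} preserves $E_\sigma\le0$ and $t_\sigma\ge1$. The remaining range of $\sigma$ is compact. For small $\mu$, the implicit function theorem therefore gives a value of $\mathbf c$ for which (i$'$)--(iii$'$) hold, with $\xi_1$ slightly larger than $\xi_e$. We take this value as the origin.
\end{proof}

\end{document}
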